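# Anabelian geometry of rings of S-integers without density hypotheses

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a number field and $S$ a set of places containing the archimedean ones. Let $K_S$ be the maximal extension unramified outside $S$, and put $G_{K,S}=\mathrm{Gal}(K_S/K)$. Write $\mathcal P(S)$ for the set of rational primes invertible in $\mathcal O_{K,S}$. Let $X$ be the set of finite primes of $K_S$ above $S$, and let $D_x$ be the decomposition group of $x\in X$. For a fixed $p\in\mathcal P(S)$, let $\chi$ be the $p$-adic cyclotomic character.

### Previous results

For finite $S$ with $|\mathcal P(S)|\ge2$, Ivanov [I1, Theorem 1.1] proved that, given $(G_{K,S},p)$, the following data determine one another:

- the groups $D_x$;
- the character $\chi$ on an open subgroup;
- the $S$-class groups of the totally imaginary finite subextensions;
- the numbers $|S(L)|$ for all finite subextensions $L$.

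He recovered these data from $(G_{K,S},p)$ only under an unproved finiteness hypothesis on Tate–Shafarevich groups.

Later unconditional results need $S$ to be infinite. Ivanov [I2] treated stable sets, which have positive density. Shimizu [S1] recovered $\chi$ on an open subgroup for infinite $S$ satisfying a condition on Frobenius elements. He also proved Neukirch–Uchida theorems for $G_{K,S}$ under hypotheses that include positive upper density [S1, S2]. Shimizu and Yamaguchi [SY] note that they know no such theorem in density zero. The recent theorems of Karshon–Shusterman [KS] and OpenAI [O] concern extensions in which infinitely many primes may ramify.

### New results

For $i=1,2$, let $(K_i,S_i)$ be as above, with $S_i$ finite or infinite. **Assume that some prime $p$ lies in $\mathcal P(S_1)\cap\mathcal P(S_2)$.** Let
$$\sigma:G_{K_1,S_1}\xrightarrow{\ \sim\ }G_{K_2,S_2}$$
be any isomorphism of profinite groups. For a subextension $L$ of $K_{1,S_1}/K_1$, let $L'$ be the corresponding subextension of $K_{2,S_2}/K_2$. If $L/K_1$ is Galois, call a field isomorphism $\alpha:L\to L'$ *equivariant* if $\alpha g=\sigma(g)\alpha$ for all $g\in G_{K_1,S_1}$.

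**Theorem A.**

1. We have $\chi_2\circ\sigma=\chi_1$.
2. There is a unique bijection $X_1\to X_2$, $x\mapsto x'$, with $\sigma(D_x)=D_{x'}$. It is compatible with the group actions.
3. We have $[K_1:\mathbb Q]=[K_2:\mathbb Q]$ and $\mathcal P(S_1)=\mathcal P(S_2)$. On primes above this set, the bijection preserves residue characteristics and the local degrees of $K_i/\mathbb Q$.

Thus all the data in Ivanov's theorem are determined by $(G_{K,S},p)$ unconditionally. Indeed, the finite primes of $S(L)$ are orbits on $X$, and the $S$-class groups are quotients of abelianizations by decomposition groups. The archimedean places are counted in [I1, Proposition 4.1]. One invertible prime suffices, so the result covers $G_{\mathbb Q,\{p,\infty\}}$.

The next theorem recovers the field, and it applies to finite $S$.

**Theorem B.**

1. For every $m$ there is an effectively computable constant $C(m,p)$ with the following property. If $|\mathcal P(S_1)|\ge C(m,p)$, then every Galois subextension $L/K_1$ with $[L:\mathbb Q]\le m$ admits an equivariant isomorphism $L\to L'$. In particular, $K_1\cong K_2$ if $|\mathcal P(S_1)|\ge C([K_1:\mathbb Q],p)$.
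2. Suppose $K_1$ is totally imaginary of degree $d$, and $K_1$ embeds in $\mathbb Q_\ell$ for at least $4d^2$ primes $\ell\in\mathcal P(S_1)\smallsetminus\{p\}$. Then $K_1\cong K_2$.

For example, suppose $p\mid n$ and $n$ has at least $C([K:\mathbb Q],p)$ prime factors. By Theorems A and B, the ring $\mathcal O_K[1/n]$ is determined by its étale fundamental group among all rings of $S$-integers in which $p$ is invertible.

**Theorem C.** If $\mathcal P(S_1)$ is infinite, there is a unique equivariant isomorphism $K_{1,S_1}\to K_{2,S_2}$. It carries $(K_1,S_1)$ to $(K_2,S_2)$.

The infinite set may be arbitrarily sparse. For example, every automorphism of $G_{\mathbb Q,S}$ is inner whenever $S$ is infinite.

As in [I1], the prime $p$ is part of the input. For finite $S$, we do not prove that $\sigma$ comes from an isomorphism of the whole fields $K_{i,S_i}$.

### Method and credit

A transcendence theorem shows that distinct decomposition groups have very small intersections (§§3–4). This lets us read $\chi$ from the dualizing module (§5). The argument is modelled on the fact that the fundamental group of an acylindrical 3-manifold determines its peripheral structure. Neukirch's Brauer group argument, as adapted in [I1], then gives Theorem A. A second use of transcendence replaces Chebotarev's theorem in the reconstruction of the field (§7).

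The Waldschmidt–Masser theorem was applied to Frobenius elements by Emsalem [E], and to anabelian geometry in [O]. Recognizing a field from induced characters is an idea of [CSLMS]. Counting $\mathbb Z_p$-extensions to exclude subfields appears in [I2, S1].

## 2. Standard facts

Fix $\overline{\mathbb Q}\subset\mathbb C_p$. Let $\log$ be the $p$-adic logarithm, $\mu=\mu_{p^\infty}$, and ${}^\vee$ the Pontryagin dual. Homomorphisms of profinite groups are continuous. A completion of an infinite algebraic extension means the union of the completions of its finite subextensions. We write $C(Z,A)$ for the locally constant functions $Z\to A$.

**(F1) Global class field theory.** For a number field $F$, put $\mathcal A(F)=\mathrm{Hom}(G_F,\mathbb Q_p)$ and $\rho(F)=\dim\mathcal A(F)$. These characters are unramified outside $p$. If $N/F$ is finite Galois, then $\mathcal A(F)=\mathcal A(N)^{\mathrm{Gal}(N/F)}$.

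Let $\Sigma_F=\mathrm{Hom}(F,\overline{\mathbb Q})$. There is an $\mathrm{Aut}(F)$-equivariant injection $c:\mathcal A(F)\otimes\mathbb C_p\to\mathbb C_p^{\Sigma_F}$ such that
$$\sum_{w\nmid p}\mathrm{ord}_w(a)\,\psi(\mathrm{Frob}_w)=\sum_\tau c_\tau(\psi)\log\tau a$$
for all $a\in F^\times$ prime to $p$. Its image is the annihilator of the logarithms of the units.

Hence $\rho(F)=r_2(F)+1+\delta(F)\le[F:\mathbb Q]$, where $\delta(F)$ is the dimension of the kernel of $\log:\mathcal O_F^\times\otimes\mathbb Q_p\to F\otimes\mathbb Q_p$. This kernel can only grow with $F$, so
$$\rho(F)-\rho(F_0)\ge r_2(F)-r_2(F_0)\qquad(F_0\subset F).\tag{1}$$

**(F2) Local class field theory.** For a finite prime $v$, the space $\mathrm{Hom}(G_{F_v},\mathbb Q_p)$ has dimension $[F_v:\mathbb Q_p]+1$ if $v\mid p$. Otherwise it is the line spanned by $\log\chi$.

**(F3) The Brauer sequence** [NSW, 8.3.11 and the Kummer sequence]. If $F$ is totally imaginary and $p\in\mathcal P(S)$, the local invariants give an exact sequence
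$$0\to H^2(G_{F,S},\mu)\to\bigoplus_{v\in S\text{ finite}}\mathbb Q_p/\mathbb Z_p\xrightarrow{\ \sum\ }\mathbb Q_p/\mathbb Z_p\to0.$$

**(F4) The maximal pro-$p$ quotient** [NSW, §§8.3, 8.7, 10.4]. Suppose also that $S$ is finite. Let $F_S(p)$ be the maximal pro-$p$ subextension of $F_S/F$, with group $G_{F,S}(p)$. Then $H^j(\mathrm{Gal}(F_S/F_S(p)),\mathbb Z/p)=0$ for $j\ge1$. So $G_{F,S}(p)$ and $G_{F,S}$ have the same cohomology on $p$-primary $G_{F,S}(p)$-modules. This cohomology is finite for finite modules and vanishes above degree $2$. The Euler characteristic of $\mathbb Z/p$ is $-r_2(F)$.

**(F5) The duality criterion** [NSW, 3.4.6]. Let $\Pi$ be a pro-$p$ group of cohomological dimension $2$. Suppose $\varinjlim_U H^j(U,\mathbb Z/p)^\vee=0$ for $j=0,1$. Here $U$ runs over the open normal subgroups, and the maps are dual to corestriction. Put $I=\varinjlim_{U,n}H^2(U,\mathbb Z/p^n)^\vee$. Then
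$$H^j(\Pi,A)^\vee\cong H^{2-j}(\Pi,\mathrm{Hom}(A,I)),$$
naturally in the finite $p$-primary module $A$.

We also use local duality and Poitou–Tate duality [NSW, 7.2.6, 8.6.7, 8.6.10].

## 3. Logarithms of algebraic numbers

Let $\mathcal L$ be the $\mathbb Q$-vector space $\{\log a: a\in\overline{\mathbb Q}^\times,\ |a|_p=1\}$.

**Theorem** (Waldschmidt–Masser, $p$-adic case [W, M]; see [D, §5]). Let $A$ be an $m\times n$ matrix over $\mathcal L$ of rank less than $mn/(m+n)$. Then there are $P\in\mathrm{GL}_m(\mathbb Q)$ and $Q\in\mathrm{GL}_n(\mathbb Q)$ such that $PAQ$ has an $m'\times n'$ zero block with $m'/m+n'/n>1$.

The following consequence is essentially due to Emsalem [E].

**Lemma 1.** Let $\Gamma\subset(\overline{\mathbb Q}^\times)^m$ be a subgroup whose coordinates are $p$-adic units. There is a subgroup $\Gamma_0$, with $\Gamma/\Gamma_0$ of rank at most $m(m-1)$, having the following property. Suppose $c\in\mathbb C_p^m$ satisfies $\sum c_j\log a_j=0$ for all $a\in\Gamma$. Then $c$ is a $\mathbb C_p$-linear combination of vectors $e\in\mathbb Z^m$ such that $\prod a_j^{e_j}$ is a root of unity for all $a\in\Gamma_0$.

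*Proof.* We first show that a subspace $W\subset\mathbb C_p^m$ with $W\cap\mathbb Q^m=0$ satisfies
$$\dim_{\mathbb Q}(W\cap\mathcal L^m)\le m(m-1).$$
Use induction on $m$, the case $m\le1$ being clear. Suppose $W\cap\mathcal L^m$ contains $n>m(m-1)$ vectors independent over $\mathbb Q$. They form a matrix of rank at most $m-1<mn/(m+n)$. Take a zero block as in the theorem, and put $k=m-m'$. Then $1\le k<m$, because the columns of $PAQ$ are nonzero. The $n'$ columns through the block lie in the intersection of $PW$ with a coordinate subspace of dimension $k$. By induction $n'\le k(k-1)$. This contradicts $n'>nk/m>k(m-1)$.

Now let $W$ be the $\mathbb C_p$-span of $\log\Gamma$, and let $W_0$ be the $\mathbb C_p$-span of $W\cap\mathbb Q^m$. Put $\Gamma_0=\{a\in\Gamma:\log a\in W_0\}$. The bound above, applied to $W/W_0\subset\mathbb C_p^m/W_0$, bounds the rank of $\Gamma/\Gamma_0$. The vector $c$ annihilates $W_0$, whose annihilator is spanned by integer vectors. Finally, a $p$-adic unit with logarithm zero is a root of unity. ∎

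Write $E^+$ for the maximal totally real subfield of a number field $E$.

**Lemma 2.** Let $\psi\in\mathcal A(E)\smallsetminus\mathcal A(E^+)$, and let $E_\infty/E$ be the $\mathbb Z_p$-extension it defines. The functions $\log\circ\tau$, for embeddings $\tau:E_\infty\to\overline{\mathbb Q}$, are $\mathbb C_p$-linearly independent on $\mathcal O_{E_\infty}^\times$.

*Proof.* Suppose not. By Lemma 1, there are a finite nonempty set $T$ of embeddings and nonzero integers $e_\tau$ such that the homomorphism $u\mapsto\prod_{\tau\in T}\tau(u)^{e_\tau}$ on units has image of finite rank. Replacing $E_\infty$ by a conjugate, we may assume that $T$ contains the inclusion. As $\iota$ runs over the embeddings $\overline{\mathbb Q}\to\mathbb C$, the real functions
$$f_\iota(u)=\sum_{\tau\in T}e_\tau\ln|\iota\tau u|$$
then span a finite-dimensional space.

By Dirichlet's theorem, the functions $\ln|\cdot|_z$, for the archimedean places $z$ of $E_\infty$, are linearly independent on units. Indeed, finitely many such places restrict to distinct places of a large finite layer without exhausting its archimedean places. So only finitely many places occur with nonzero coefficient in the functions $f_\iota$. We show that this is false.

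Let $N$ be the Galois closure of $E/\mathbb Q$. Since $\psi\notin\mathcal A(E^+)$, some complex conjugation $j\in G_{\mathbb Q}$ does not fix $\psi|_{G_N}$. For $g\in G_N$, write $gjg^{-1}=j\cdot(jgjg^{-1})$. The second factor acts on $E_\infty$ through $\psi(jgj)-\psi(g)$, which takes infinitely many values. After replacing $j$ by a conjugate, we therefore have $j|_{E_\infty}\notin T$.

Choose $\iota$ inducing the conjugation $j$. For all $g$ in some open subgroup of $G_E$, we still have $g^{-1}jg|_{E_\infty}\notin T$. For such $g$, the place of $E_\infty$ defined by $\iota g$ differs from those defined by $\iota g\tau$ for the other $\tau\in T$. Hence it occurs with nonzero coefficient in $f_{\iota g}$. As $g$ varies we obtain infinitely many such places, a contradiction. ∎

## 4. Decomposition groups

Call a number field $F$ *wide* if $\mu_{2p}\subset F$ and
$$4([F_v:\mathbb Q_p]+1)<[F:\mathbb Q]\quad\text{for all }v\mid p.$$
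A wide field is totally imaginary and has at least five primes above $p$. Its cyclotomic character takes values in $1+2p\mathbb Z_p\cong\mathbb Z_p$. Finite extensions of wide fields are wide.

There is a wide field unramified over $\mathbb Q$ outside $p$ and $\infty$. Take the Hilbert class field of $\mathbb Q(\mu_{p^n})$, with $n$ so large that the class number exceeds $8$ [Wa, Theorem 4.20]. The prime above $p$ is principal, so it splits completely, and the inequality follows. Consequently $K_S$ contains a wide finite extension of $K$ whenever $p\in\mathcal P(S)$.

**Lemma 3.** Let $v,w$ be finite primes of a wide field $E$. Some $\psi\in\mathcal A(E)\smallsetminus\mathcal A(E^+)$ defines a $\mathbb Z_p$-extension in which $v$ and $w$ split completely.

*Proof.* By (F2), the characters vanishing on both decomposition groups form a subspace of codimension less than $[E:\mathbb Q]/2$. By (1), the subspace $\mathcal A(E^+)$ has codimension at least $[E:\mathbb Q]/2$. ∎

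**Proposition 4.** Let $F$ be wide, let $p\in\mathcal P(S)$, and let $\Omega$ be $F_S$ or $F_S(p)$. Let $x\ne y$ be finite primes of $\Omega$ above $S$.

(a) The field $\Omega_x$ has no cyclic extension of degree $p$.

(b) The character $\chi$ is injective on every pro-$p$ subgroup of $D_x\cap D_y\subset\mathrm{Gal}(\Omega/F)$. In particular, $\mathrm{cd}_p(D_x\cap D_y)\le1$.

Statements of type (a) go back to Kuz'min; see [NSW, Chapter X]. The proof of (b) follows the usual Kummer argument (compare [KS, §5]), with Lemma 2 in place of weak approximation.

*Proof.* Let $h_x,h_y$ be elements of the local absolute Galois groups of $F$ at $x,y$. Suppose they induce the same $h\in\mathrm{Gal}(\Omega/F)$, and $\chi(h)=1$. We claim that $h_x$ fixes all $p$-th roots of elements of $(\Omega^h)_x$.

Since $h$ fixes $x$ and $y$, these primes remain distinct on $\Omega^h$. Let $E\subset\Omega^h$ be any finite extension of $F$ on which they induce distinct primes $v,w$. As $h$ fixes $\mu$, there is a homomorphism
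$$\kappa_x:E_v^\times\to\varprojlim\mu_{p^n}(\Omega)\cong\mathbb Z_p,\qquad b\mapsto\bigl(h_x(b^{1/p^n})/b^{1/p^n}\bigr)_n.$$
Define $\kappa_y$ on $E_w^\times$ likewise. It suffices to show that $\kappa_x=0$.

Let $E_\infty\subset\Omega$ be given by Lemma 3. The primes $x,y$ embed $E_\infty$ in $E_v,E_w$. All $p$-power roots of an $S$-unit $u\in E_\infty$ lie in $\Omega$, so
$$\kappa_x(u)=\kappa_y(u).\tag{2}$$
On local units, $\kappa_x$ vanishes if $v\nmid p$. If $v\mid p$, it is a $\mathbb C_p$-linear combination of the functions $\log\circ\tau$, for the continuous embeddings $\tau:E_v\to\mathbb C_p$. The same holds for $\kappa_y$. The resulting embeddings of $E_\infty$ are pairwise distinct. By (2) and Lemma 2, both $\kappa_x$ and $\kappa_y$ therefore vanish on local units. Applying (2) to a generator of a positive power of the ideal $v$ now gives $\kappa_x=0$. This proves the claim.

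For (a), take $h_y=1$ and any $h_x$ fixing $\Omega_x$. The claim shows that every element of $\Omega_x$ is a $p$-th power.

For (b), suppose $h\in D_x\cap D_y\cap\ker\chi$ generates a nontrivial pro-$p$ group. By Kummer theory, $h$ moves a $p$-th root of some element of $\Omega^h$. This contradicts the claim. ∎

For $F$ wide, call a closed subgroup $J\subset G_{F,S}$ *$\chi$-local* if $H^2(J_0,\mu)\cong\mathbb Q_p/\mathbb Z_p$ for every open $J_0\subset J$. This property depends only on $J$ and $\chi|_J$.

**Lemma 5.** The subgroup $J$ is $\chi$-local if and only if $J\subset D_x$ and $p^\infty\nmid[D_x:J]$ for some $x\in X$. In that case $J$ fixes no other point of $X$. Moreover, $H^2(D_x,\mu)\to H^2(F_x,\mu)$ is bijective.

*Proof.* Call $x$ *heavy* for $J$ if $p^\infty\nmid[D_x:D_x\cap J]$. Let $E$ be the fixed field of $J$. Restriction multiplies local invariants by the local degree. So $H^2(E_x,\mu)$ is $\mathbb Q_p/\mathbb Z_p$ if $x$ is heavy, and zero otherwise. Passing to the limit in (F3) gives a map
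$$H^2(J,\mu)\to\prod_{x\in J\backslash X}H^2(E_x,\mu).\tag{3}$$

This map is injective. Indeed, if a class stays nonzero at every finite level, the primes where its invariant is nonzero form an inverse system of finite nonempty sets. The map is also onto any one or two factors, since at each finite level a third prime can correct the sum of the invariants.

Thus $H^2(J,\mu)\ne0$ exactly when a heavy point exists, and $H^2(J,\mu)\cong\mathbb Q_p/\mathbb Z_p$ exactly when the heavy points form one $J$-orbit. Open subgroups of $J$ have the same heavy points. So $J$ is $\chi$-local exactly when it has one heavy point, which it must then fix.

Conversely, suppose $J$ fixes a heavy point $x$. If $y\ne x$ were heavy, then $H^2(J\cap D_y,\mu)\ne0$, contrary to Proposition 4(b). So $J$ is $\chi$-local. The same proposition shows that $J$ fixes no second point. The last assertion follows from (3) with $J=D_x$. ∎

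## 5. The dualizing module determines the cyclotomic character

**Proposition 6.** Let $F_1,F_2$ be wide, and let $S_1,S_2$ be finite with $p\in\mathcal P(S_i)$. Every isomorphism $G_{F_1,S_1}(p)\cong G_{F_2,S_2}(p)$ preserves the cyclotomic character. If such an isomorphism exists, then $[F_1:\mathbb Q]=[F_2:\mathbb Q]$.

*Proof.* The degrees agree by (F4). Identify both groups with $\Pi$. In this proof, $X_i$ is the profinite set of finite primes of $F_{i,S_i}(p)$ above $S_i$, and $\mu_i=(\mathbb Q_p/\mathbb Z_p)(\chi_i)$.

**Step 1: the dualizing module.** This description is classical [NSW, §10.9], and we check it in our setting. Fix $i$. For $U\subset\Pi$ open and normal with fixed field $L$, the Poitou–Tate sequence begins
$$\begin{aligned}0\to\mu_{p^n}(L)&\to\prod_v\mu_{p^n}(L_v)\to H^2(U,\mathbb Z/p^n)^\vee\to H^1(U,\mu_{p^n})\\&\to\prod_vH^1(L_v,\mu_{p^n})\to H^1(U,\mathbb Z/p^n)^\vee\to H^2(U,\mu_{p^n}).\end{aligned}$$
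Here $v$ runs over the finite primes above $S_i$.

Pass to the direct limit over $U$. The groups $H^1(U,\mu_{p^n})$ and $H^2(U,\mu_{p^n})$ die. So does the product of the local $H^1$, by Proposition 4(a) and compactness of $X_i$. Hence $\varinjlim H^1(U,\mathbb Z/p)^\vee=0$. The same holds in degree $0$, because $\Pi$ is infinite. Also $\mathrm{cd}\,\Pi=2$ by (F3) and (F4). So (F5) applies, and
$$I\cong C(X_i,\mu_i)/\mu_i\qquad(i=1,2).$$
The module $I$ depends only on $\Pi$. Put $B_i=\mathbb Z_p[[X_i]](\chi_i^{-1})$. Dualizing gives two exact sequences with the same first term:
$$0\to I^\vee\to B_i\to\mathbb Z_p(\chi_i^{-1})\to0.\tag{4}$$

**Step 2: $\chi_1=\chi_2$ on $J=D_x\cap D_y$ for $x\ne y$ in $X_1$.** The nonzero element $[x]-[y]\in I^\vee$ is a $J$-eigenvector with character $\chi_1^{-1}$. By (4) for $i=2$, the module $\mathbb Z_p[[X_2]]$ has a nonzero $J$-eigenvector with character $\chi_2\chi_1^{-1}$. Its image in some $\mathbb Z_p[U\backslash X_2]$ is nonzero, so this character has finite order on $J$. It takes values in the torsion-free group $1+2p\mathbb Z_p$, so it is trivial on $J$.

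**Step 3: $H^1(\Pi,B_1(\chi_2))=0$ in continuous cohomology.** Write $B_1(\chi_2)$ as the inverse limit of the finite modules $(\mathbb Z/p^n)[U\backslash X_1](\chi_2\chi_1^{-1})$. Their cohomology groups are finite, so cohomology commutes with this limit. By (F5),
$$H^1(\Pi,B_1(\chi_2))^\vee\cong H^1\bigl(\Pi,C(X_1,I)(\chi_1\chi_2^{-1})\bigr).$$
Use $I\cong C(X_1,\mu_1)/\mu_1$ and the normalization $f(x,y)\mapsto f(x,y)-f(x,x)$. The coefficient module on the right becomes the module of locally constant functions
$$X_1\times X_1\to A:=(\mathbb Q_p/\mathbb Z_p)(\chi_1^2\chi_2^{-1})$$
that vanish on the diagonal. This is the direct limit of the modules $C(Z,A)$, for $\Pi$-stable compact open sets $Z$ disjoint from the diagonal.

Let $J$ be the stabilizer of a point of such a $Z$. By Proposition 4(b), either $J=1$, or $J\cong\mathbb Z_p$ and $\chi_1|_J\ne1$. By Step 2, $J$ acts on $A$ through $\chi_1$. Since $A$ is divisible, $H^1(J,A)=0$ in both cases.

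By Shapiro's lemma, a class in $H^1(\Pi,C(Z,A))$ therefore vanishes on each orbit $O\subset Z$. Now $C(O,A)$ is the direct limit of the modules $C(Z',A)$ over the stable clopen neighbourhoods $Z'$ of $O$. So the class vanishes on one such neighbourhood. Finitely many of these cover $Z$, and they can be made disjoint. Thus $H^1(\Pi,C(Z,A))=0$, which proves Step 3.

**Step 4: conclusion.** Extend the inclusion $I^\vee\to B_1$ to a continuous $\mathbb Z_p$-linear map $f:B_2\to B_1$. The cocycle $g\mapsto gf-f$ has values in $\mathrm{Hom}(\mathbb Z_p(\chi_2^{-1}),B_1)=B_1(\chi_2)$. By Step 3, we can choose $f$ to be $\Pi$-equivariant.

Suppose $\chi_1\ne\chi_2$. The induced map $\mathbb Z_p(\chi_2^{-1})\to\mathbb Z_p(\chi_1^{-1})$ is then zero. So $f$ retracts $B_2$ onto $I^\vee$, and (4) splits for $i=2$. Hence $\mathbb Z_p[[X_2]]$ has a $\Pi$-invariant element of augmentation $1$.

By Lemma 3 and the finiteness of $S_2$, there is an open normal $U$ such that every $\Pi$-orbit in $U\backslash X_2$ has size divisible by $p$. Every invariant element therefore has augmentation divisible by $p$, a contradiction. ∎

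## 6. Proof of Theorem A

Identify both Galois groups with $G$ through $\sigma$. In Steps 1–3, assume that $K_1$ and $K_2$ are wide. Put $\mu_i=(\mathbb Q_p/\mathbb Z_p)(\chi_i)$ and $\varepsilon=\chi_2\chi_1^{-1}$. Let $T_i=\{x\in X_i:\varepsilon(D_x)=1\}$.

**Step 1: $T_1$ and $T_2$ correspond.** For $x\in T_1$, the group $D_x$ is $\chi_1$-local, hence $\chi_2$-local. By Lemma 5, $D_x\subset D_{x'}$ for a unique $x'\in X_2$, and $p^\infty$ does not divide the index. Thus $\varepsilon(D_{x'})$ is finite, hence trivial, and $x'\in T_2$. By symmetry, $D_{x'}\subset D_{x''}$ for some $x''\in X_1$. Lemma 5 forces $x''=x$. We obtain a $G$-equivariant bijection $T_1\to T_2$ with $D_x=D_{x'}$.

**Step 2: $X_i\smallsetminus T_i$ has finitely many $G$-orbits.** Consider
$$Z=\ker\Bigl(H^2(G,\mu_1)\to\prod_{x\in T_1}H^2(D_x,\mu_1)\Bigr).$$
By (F3) and Lemma 5, $Z$ is the group of families with sum zero in $\bigoplus_{G\backslash(X_1\smallsetminus T_1)}\mathbb Q_p/\mathbb Z_p$. By symmetry, it suffices to prove that $Z$ has finite corank.

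View $G$ as $G_{K_2,S_2}$. A class in $Z$ is locally trivial at the primes below $T_2$, by Step 1. At the other finite primes $v\in S_2$, local duality gives
$$H^2(K_{2,v},\mu_1)^\vee=H^0(K_{2,v},\mathbb Z_p(\varepsilon))=0.$$
So $Z\subset\text{Ш}^2(G,\mu_1)$. By Poitou–Tate duality, the dual of this last group is $\varprojlim_n\text{Ш}^1(G,(\mathbb Z/p^n)(\varepsilon))$.

The character $\varepsilon$ has values in a copy of $\mathbb Z_p$, so it is unramified outside $p$. Locally trivial classes are also unramified outside $p$. The inverse limit therefore embeds in $H^1(G_{K_2,\{v\mid p\infty\}},\mathbb Z_p(\varepsilon))$, which is finitely generated over $\mathbb Z_p$. This proves Step 2.

**Step 3: reduction to finite sets.** Consider the $x\in T_1$ such that neither $x$ nor $x'$ lies above $p$. For these,
$$D_x\cap\ker\chi_1=D_{x'}\cap\ker\chi_2.$$
The image of this group in the maximal pro-$p$ quotient $G(p)$ is the inertia group on both sides. This is because, away from $p$, the cyclotomic character is injective on the unramified quotient $\mathbb Z_p$ of the local pro-$p$ Galois group.

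By Step 2, the quotient of $G(p)$ by all these inertia groups equals $G_{K_i,S_i^0}(p)$ for both $i$, with $S_i^0$ finite and $p\in\mathcal P(S_i^0)$. Proposition 6 gives $\chi_1=\chi_2$ and equality of degrees. Thus $T_i=X_i$, and Step 1 gives part 2.

**Step 4: arbitrary base fields.** Choose an open normal $U\subset G$ whose two fixed fields are wide. They have equal degrees, hence so do $K_1$ and $K_2$. There is a unique bijection $x\mapsto x'$ with $D_x\cap U=D_{x'}\cap U$. By uniqueness it is $G$-equivariant, so $D_x=D_{x'}$. This proves part 2.

The $G$-modules $\mu_1,\mu_2$ restrict to the same $U$-module $A$. Each of them defines an action of $G$ on
$$\mathrm{coker}\Bigl(H^2(U,A)\to\bigoplus_{x\in U\backslash X_1}H^2(D_x\cap U,A)\Bigr),$$
and the two actions differ by $\varepsilon$. By (F3) and Lemma 5, applied on side $i$, the cokernel is $\mathbb Q_p/\mathbb Z_p$ and the $i$-th action is trivial. Hence $\varepsilon=1$, which is part 1.

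Finally, let $\ell\in\mathcal P(S_1)$ and let $x\in X_1$ lie above $\ell$. Proposition 4(a), applied with $\ell$ in place of $p$, and (F2) give
$$\dim\mathrm{Hom}(D_x,\mathbb Q_\ell)=[K_{1,x}:\mathbb Q_\ell]+1\ge2.$$
The group $D_x=D_{x'}$ is a quotient of the absolute Galois group of $K_{2,x'}$. So $x'$ lies above $\ell$, and $[K_{2,x'}:\mathbb Q_\ell]\ge[K_{1,x}:\mathbb Q_\ell]$.

Sum these inequalities over the primes of $K_1$ above $\ell$. Since the global degrees agree, all of them are equalities, and every prime of $K_2$ above $\ell$ occurs. Thus $\ell\in\mathcal P(S_2)$. Symmetry completes part 3. ∎

## 7. Reconstruction of the field

Keep the identification of the two groups with $G$, and put $\mathcal P=\mathcal P(S_1)=\mathcal P(S_2)$. Corresponding finite extensions $M,M'$ have the same degree. Their finite primes above $S_1,S_2$ correspond, and we write $w\mapsto w'$. The isomorphism $\sigma$ also identifies $\mathcal A(M)$ with $\mathcal A(M')$. Let $c,c'$ be the two maps of (F1) on this common space. The group $G_{\mathbb Q}$ acts $\mathbb C_p$-linearly on $\mathbb C_p^{\Sigma_M}\oplus\mathbb C_p^{\Sigma_{M'}}$ by permuting coordinates.

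**Lemma 7.** Let $W$ be a finite set of at least $4[M:\mathbb Q]^2$ primes of $M$ above $\mathcal P\smallsetminus\{p\}$. There are $a\in M^\times$ and $b\in M'^\times$ with
$$(a)=\prod_{w\in W}w^{k_w}\ne(1),\qquad(b)=\prod_{w\in W}(w')^{k'_w},\qquad(\mathrm Nw)^{k_w}=(\mathrm Nw')^{k'_w},$$
such that the $G_{\mathbb Q}$-stable subspace
$$R=\Bigl\{(n,n'):\ \sum_\tau n_\tau\otimes\tau a=\sum_{\tau'}n'_{\tau'}\otimes\tau'b\ \text{ in }\mathbb C_p\otimes_{\mathbb Z}\overline{\mathbb Q}^\times\Bigr\}$$
contains $(c(\psi),c'(\psi))$ for every $\psi\in\mathcal A(M)\otimes\mathbb C_p$.

*Proof.* By Theorem A, $w$ and $w'$ have the same residue characteristic. So we can choose generators $a_w,b_w$ of positive powers of $w,w'$ with equal absolute norms.

On the common decomposition group, $\psi=t_w\log\chi$ for some constant $t_w$, by (F2). Hence
$$\psi(\mathrm{Frob}_w)=t_w\log\mathrm Nw,\qquad\psi(\mathrm{Frob}_{w'})=t_w\log\mathrm Nw'.$$
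By (F1),
$$\sum_\tau c_\tau(\psi)\log\tau a_w=\sum_{\tau'}c'_{\tau'}(\psi)\log\tau'b_w.$$
Apply Lemma 1, with $m=2[M:\mathbb Q]$, to the group $\Gamma$ generated by the tuples $((\tau a_w)_\tau,(\tau'b_w)_{\tau'})$. It is free of rank $|W|>m(m-1)$. Any nontrivial element of $\Gamma_0$ supplies $a$ and $b$. ∎

**Proof of Theorem B(2).** Apply Lemma 7 to $M=K_1$, taking for $W$ primes of local degree one above $4d^2$ distinct rational primes. The primes $w'$ also have local degree one, so $k_w=k'_w$.

Choose $w\mid\ell$ with $k_w\ne0$, and a valuation of $\overline{\mathbb Q}$ above $\ell$. Exactly one embedding $\tau_0$ of $K_1$ induces $w$, and exactly one embedding $\tau'_0$ of $K_2$ induces $w'$. Applying the valuation to the equation defining $R$ gives $n_{\tau_0}=n'_{\tau'_0}$ on $R$. As $R$ is $G_{\mathbb Q}$-stable, $n_{g\tau_0}=n_{\tau_0}$ on $R$ whenever $g$ fixes $\tau'_0$.

Call two embeddings of $K_1$ equivalent if their coordinates agree on $R$. The group $G_{\mathbb Q}$ permutes the classes transitively, so they have equal size. There are at least $\rho(K_1)>d/2$ classes, so they are singletons. Thus every $g$ fixing $\tau'_0$ fixes $\tau_0$. This gives $\tau_0K_1\subset\tau'_0K_2$, and the degrees are equal. ∎

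To handle primes of arbitrary degree, we use induced characters.

**Lemma 8.** Let $U\subset G$ be open, with fixed fields $L,L'$, where $L$ is totally imaginary of degree $d$. Let $\eta:U\to\mathbb C_p^\times$ have order at most $q$, and let $M/L$ be the cyclic extension it defines. Suppose that

- the representation $\mathrm{Ind}_{G_L}^{G_{\mathbb Q}}\eta$ is irreducible, and
- at least $4d^2q^2$ primes of $L$ above $\mathcal P\smallsetminus\{p\}$ split completely in $M$.

Then $\mathrm{Ind}_{G_L}^{G_{\mathbb Q}}\eta\cong\mathrm{Ind}_{G_{L'}}^{G_{\mathbb Q}}\eta$.

*Proof.* Take $4d^2q^2$ of the split primes, and form $W$ by choosing one prime of $M$ above each. Let $a,b,R$ be as in Lemma 7. Put $A=U/\ker\eta$ and
$$E=\{n\in\mathbb C_p^{\Sigma_M}: n_{\tau s}=\eta(s)^{-1}n_\tau\text{ for all }\tau\text{ and all }s\in A\}.$$
Define $E'$ likewise for $M'$. These are the two induced representations.

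The image of $c$ is the kernel of the $A$-equivariant map $\mathbb C_p^{\Sigma_M}\to\mathrm{Hom}(\mathcal O_M^\times,\mathbb C_p)$. The source is $d$ copies of the regular representation of $A$. By Dirichlet's theorem, the target embeds in $d/2$ copies. So some $\psi\ne0$ has $c(\psi)\in E$. By equivariance, $c'(\psi)\in E'$. Since $E$ is irreducible, $R\cap(E\oplus E')$ projects onto $E$.

Suppose $E\not\cong E'$. Their dimensions agree, so $E$ is not a constituent of $E'$. By semisimplicity, $E\oplus0\subset R$. Taking a vector of $E$ supported on one $A$-orbit gives
$$\sum_{s\in A}\eta(s)^{-1}\otimes s(a)=0\quad\text{in }\mathbb C_p\otimes M^\times.$$
Apply $\mathrm{ord}_w$ for some $w\in W$ with $k_w\ne0$. By the choice of $W$, only $s=1$ contributes. This gives $k_w=0$, a contradiction. ∎

**Proposition 9.** Let $L/K_1$ be a Galois subextension, with $L$ totally imaginary of degree $d\ge12$ over $\mathbb Q$. Put $t=(d!)^2$, and let $q$ be the least power of $p$ exceeding $4d^2t^{t+2}$. If $|\mathcal P|>4d^2q^{d+2}$, there is an equivariant isomorphism $L\to L'$.

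*Proof.* Let $U\subset G$ correspond to $L$, and put $\rho=\rho(L)\le d$. Let $N$ be the Galois closure of $LL'/\mathbb Q$, with group $\Delta$ of order at most $t$. Put
$$Y=\mathrm{Hom}(U,\mathbb Z_p)/q,\qquad\Lambda=\mathrm{Hom}(G_N,\mathbb Z_p).$$
Then $|Y|=q^\rho$, and $\Lambda$ is free of rank at most $t$. Fix $\mathbb Z/q\hookrightarrow\mathbb C_p^\times$, and view elements of $Y$ and $\Lambda/q$ as characters. Restriction through $G_L$ and through $G_{L'}$ gives two maps $i,i':Y\to\Lambda/q$. We have $|\ker i|\le[N:L]\le t$.

**Step 1: most characters are generic.** Call $\eta\in Y$ *generic* if the stabilizer of $i\eta$ in $\Delta$ is exactly $\mathrm{Gal}(N/L)$. Otherwise $i\eta$ is fixed by one of at most $t$ subgroups
$$\Delta_0=\langle\mathrm{Gal}(N/L),g\rangle=\mathrm{Gal}(N/L_0),\qquad L_0\subsetneq L.$$
By (1), $\Lambda^{\Delta_0}$ has rank $\rho(L_0)\le\rho-d/4\le\rho-3$.

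On $(\Lambda/q)^{\Delta_0}$, multiplication by $|\Delta_0|$ equals the trace. So its image lies in the image of $\Lambda^{\Delta_0}$, and its kernel has order at most $t^t$. Hence $|(\Lambda/q)^{\Delta_0}|\le t^tq^{\rho-3}$. Summing over $\Delta_0$ and allowing for $\ker i$, we get
$$\#\{\text{non-generic }\eta\}\le t^{t+2}q^{\rho-3}<\frac{q^{\rho-2}}{4d^2}.\tag{5}$$

**Step 2: an isomorphism that matches many characters.** Each prime of $L$ above $\mathcal P\smallsetminus\{p\}$ defines a homomorphism $Y\to\mathbb Z/q$ by evaluation at Frobenius. There are at most $q^d$ such homomorphisms, so one is shared by at least $4d^2q^2$ primes. Its kernel $Y_0$ has order at least $q^{\rho-1}$. By (5), at least $q^{\rho-1}/2$ elements of $Y_0$ are generic.

Let $\eta\in Y_0$ be generic. The restriction of $\mathrm{Ind}_{G_L}^{G_{\mathbb Q}}\eta$ to $G_N$ is a sum of $d$ distinct characters, permuted transitively. So this representation is irreducible, and Lemma 8 applies. Restricting its conclusion to $G_N$ gives $i'\eta=g\,i\eta$ for some $g\in\Delta$.

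The stabilizer of this character is $\mathrm{Gal}(N/gL)$, and it contains $\mathrm{Gal}(N/L')$. Since the degrees agree, $gL=L'$. The subgroup
$$Y_g=\{\eta\in Y:i'\eta=g\,i\eta\}$$
depends only on $g|_L$. There are at most $d$ isomorphisms $L\to L'$, and their subgroups $Y_g$ cover the generic elements of $Y_0$. So we may fix $g$ with $gL=L'$ and $[Y:Y_g]\le2dq$.

**Step 3: this isomorphism is equivariant.** Let $\gamma\in G$, with lifts $\gamma_1\in G_{K_1}$ and $\gamma_2\in G_{K_2}$. The element $\gamma$ acts on $Y$ by conjugation, and
$$i(\gamma\eta)=\gamma_1\,i\eta,\qquad i'(\gamma\eta)=\gamma_2\,i'\eta.$$
The group $Y_g\cap\gamma^{-1}Y_g$ has order at least $q^{\rho-2}/(4d^2)$. By (5), it contains a generic $\eta$. For this $\eta$,
$$g\gamma_1\,i\eta=i'(\gamma\eta)=\gamma_2g\,i\eta.$$
Genericity gives $g\gamma_1=\gamma_2g$ on $L$. Thus $g|_L$ is equivariant. ∎

**Proof of Theorem B(1).** Apply Proposition 9 to $L(\mu_{p^5})$. This field is totally imaginary, Galois over $K_1$, and of degree $d$ with $16\le d\le mp^5$. Take $C(m,p)$ to be one more than the largest value of $4d^2q^{d+2}$ in this range. An equivariant isomorphism maps the fixed field of each subgroup onto the corresponding fixed field. So it restricts to $L\to L'$ and to $K_1\to K_2$. ∎

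**Proof of Theorem C.** By Theorem B(1), for every finite Galois subextension $L/K_1$, the set of equivariant isomorphisms $L\to L'$ is finite and nonempty. These sets form an inverse system under restriction. An element of the limit is an equivariant isomorphism $\alpha:K_{1,S_1}\to K_{2,S_2}$, and $\alpha K_1=K_2$.

By Proposition 4(a), the finite primes in $S_i$ are exactly those that ramify in $K_{i,S_i}$. Hence $\alpha S_1=S_2$.

Two equivariant isomorphisms differ by an automorphism $\beta$ of $K_{1,S_1}$ that commutes with $G$. Such a $\beta$ preserves every finite subextension $L$ and acts trivially on $\mathcal A(L)$. So $\rho(L^\beta)=\rho(L)$. If $L$ is totally imaginary, (1) forces $L^\beta=L$. These fields exhaust $K_{1,S_1}$, so $\beta=1$. ∎
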